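# Learning covariance spectra and distances when p is large: minimax rates, sharp constants and phase transitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Chen showed that equality of two $p\times p$ covariance matrices can be tested from $n\ll p$ observations. We determine how well one can learn how much the matrices differ. We treat the spectrum of one covariance matrix, the spectrum of a difference of two, and their nuclear-norm distance. For all $n$ and $p$, each has minimax risk of order $\log(1+\sqrt{p/n})/\log p$ under a fourth-moment condition. We find the exact constants when $n=o(p)$ and $n=p^{1-o(1)}$. When $n$ is polynomially smaller than $p$, we find the exact limiting risk of every continuous rotation-invariant functional of the pair, between transitions at $n=p^{1-2/k}$.

## 1. Introduction

### 1.1 The problem

We observe two independent i.i.d. samples in $\mathbb R^p$, of sizes $n_1,n_2$, with unknown means and covariances $\Sigma_1,\Sigma_2$. Put $n=\min(n_1,n_2)$. Fix $\kappa\ge2$. Each population belongs to the class $\mathcal P_\kappa$ of laws whose mean $\mu$ and covariance $\Sigma$ satisfy

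$$0\preceq\Sigma\preceq I,\qquad \operatorname{Var}\big((X-\mu)^\top B(X-\mu)\big)\le\kappa\|B\|_F^2\quad\text{for all symmetric }B.$$

Given $\Sigma\preceq I$, the second condition holds for Gaussian laws. It also holds in the factor models of [LC] and [KV], with $\kappa=\max(2,\mathbb Ez^4-1)$ for standardized factors $z$.

Write $\|\cdot\|$ and $\|\cdot\|_*$ for the operator and nuclear norms, and $\lambda_1\ge\dots\ge\lambda_p$ for eigenvalues. We study the minimax expected loss over $\mathcal P_\kappa$ in three problems.

| Risk | Loss |
|---|---|
| $R_{\rm spec}$ (one sample of size $n$) | $p^{-1}\sum_i\lvert\hat\lambda_i-\lambda_i(\Sigma)\rvert$ |
| $R_{\rm diff}$ | $p^{-1}\sum_i\lvert\hat\lambda_i-\lambda_i(\Sigma_1-\Sigma_2)\rvert$ |
| $R_{\rm dist}$ | $\lvert\hat D-p^{-1}\lVert\Sigma_1-\Sigma_2\rVert_*\rvert$ |

For sorted estimates, the first two losses are Wasserstein-1 distances between spectral distributions. The triangle inequality gives $R_{\rm dist}\le R_{\rm diff}$.

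### 1.2 Previous results

**Two samples.** Li and Chen [LC] estimate $\operatorname{tr}(\Sigma_1-\Sigma_2)^2$ by U-statistics and use it to test $\Sigma_1=\Sigma_2$. Other distances have consistent estimators in the proportional regime [CTZM]. Chen, Li, Tian and Zhu [CLTZ] estimate the unnormalized squared Bures–Wasserstein distance optimally, with $n\gtrsim p$.

**One spectrum.** Sample eigenvalues have risk $O(\sqrt{p/n})$. El Karoui [EK] proved that consistent estimation is possible when $n\asymp p$. The best finite-sample bound I know in that regime is due to Kong and Valiant [KV, Theorem 2]. It gives $O(\log\log p/\log p)$ when $n\asymp p$, and consistency when $n=p^{1-o(1)}$. Their lower bound, taken from [LNW], concerns the relative error for a single moment.

To my knowledge, the minimax rate has remained open. Thépaut and Verzelen [TV], who obtain logarithmic minimax rates in an additive Gaussian model, point out that the optimality of the Kong–Valiant rate was not established. Deitmar [D] gives numerical evidence for a $1/\log n$ barrier. The analogous problem for quantum states was recently settled; see Bakshi, Singh and Tan [BST] and the lower bound of Wang cited there.

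### 1.3 New results

Put
$$\rho=\frac{\log(1+\sqrt{p/n})}{\log p}.$$

**Theorem 1 (minimax rate).** *There are an absolute $c>0$ and a constant $C_\kappa$ such that, for all $p\ge2$ and $n_1,n_2\ge1$,*
$$c\rho\ \le\ R_{\rm spec},\ R_{\rm diff},\ R_{\rm dist}\ \le\ C_\kappa\rho .$$
*The lower bounds hold for centered Gaussian data, even if $\Sigma_2=I/2$ is known.*

The rate is therefore $1/\log p$ when $n\asymp p$. Accuracy $\varepsilon$ takes $\Theta(p/(\varepsilon\log p)^2)$ observations for $\varepsilon\lesssim1/\log p$, and $p^{1-\Theta(\varepsilon)}$ for larger $\varepsilon$, up to a small constant. The lower bound shows that the Kong–Valiant bound has the right order when $p/n$ exceeds a power of $\log p$. For $n\gtrsim p$, the upper bound improves on both earlier rates. It is attained in polynomial time if $n\le p$ or the data are sub-Gaussian (Section 7).

Let $E_k(f)$ be the error of best uniform approximation of $f$ on $[-1,1]$ by polynomials of degree at most $k$. Bernstein proved that $kE_k(|x|)$ converges to a constant $\beta=0.2801\ldots$ (see [CL]).

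**Theorem 2 (sharp constants).** *Suppose $n_1=n_2=n$, $p/n\to\infty$ and $\log(p/n)=o(\log p)$. Then*
$$R_{\rm spec}\sim\frac\pi8\,\frac{\log(p/n)}{\log p},\qquad R_{\rm diff}\sim\frac\pi4\,\frac{\log(p/n)}{\log p},\qquad R_{\rm dist}\sim\frac\beta2\,\frac{\log(p/n)}{\log p}.$$

For smaller samples we can treat all continuous invariant functionals at once. Fix $l\in[0,1)$. Let $\mathcal S$ be the set of pairs $\Sigma=(\Sigma_1,\Sigma_2)$ of symmetric matrices, of any common size $q$, with $lI\preceq\Sigma_1,\Sigma_2\preceq I$. Let $\mathbf m_k(\Sigma)$ list the mixed moments $q^{-1}\operatorname{tr}(\Sigma_{w_1}\cdots\Sigma_{w_j})$ for $1\le j\le k$ and $w\in\{1,2\}^j$. We use the maximum norm on these vectors.

Call $\Phi:\mathcal S\to\mathbb R$ *continuous* if for every $\eta>0$ there are $j$ and $\zeta>0$ such that $|\mathbf m_j(\Sigma)-\mathbf m_j(\Sigma')|\le\zeta$ implies $|\Phi(\Sigma)-\Phi(\Sigma')|\le\eta$. Such a functional is bounded, because the moment vectors lie in a cube. Define
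$$\omega_k(\Phi)=\tfrac12\lim_{\zeta\downarrow0}\ \sup\big\{|\Phi(\Sigma)-\Phi(\Sigma')|:\ |\mathbf m_k(\Sigma)-\mathbf m_k(\Sigma')|\le\zeta\big\}.$$

**Theorem 3 (exact risk for large $p$, small $n$).** *Fix $k\ge2$ and a continuous $\Phi$. Let $n_1=n_2=n$ and $p\to\infty$, with*
$$n/p^{1-2/k}\to\infty,\qquad n/p^{1-2/(k+1)}\to0.$$
*Over laws in $\mathcal P_\kappa$ with covariance pair in $\mathcal S$, the minimax mean absolute error for $\Phi$ converges to $\omega_k(\Phi)$. The same holds over Gaussian laws.*

In the minimax sense, the data reveal the mixed moments of degree at most $k$ and nothing else. Here are three consequences.

* For $1\ll n\ll p^{1/3}$, estimates of $\operatorname{tr}\Sigma_1$, $\operatorname{tr}\Sigma_2$ and the three Li–Chen quantities $\operatorname{tr}\Sigma_1^2$, $\operatorname{tr}\Sigma_2^2$, $\operatorname{tr}\Sigma_1\Sigma_2$ attain the limiting minimax risk of every continuous functional.
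* For $l=0$, continuous $f$ and $\Phi=p^{-1}\operatorname{tr}f(\Sigma_1-\Sigma_2)$, the duality (9) below gives $\omega_k=E_k(f)$. Since $E_2(|x|)=E_3(|x|)=1/8$ and risk is monotone in $n$, we get $R_{\rm dist}\to1/8$ for $1\ll n\ll\sqrt p$.
* Take $p^{-1}$ times the squared Bures–Wasserstein distance or, for $l>0$, the Gaussian Kullback–Leibler divergence or squared affine-invariant distance. These are continuous by the Weierstrass theorem. At $\Sigma_2=I$, each equals $p^{-1}\operatorname{tr}f(\Sigma_1)$ with $f$ not a polynomial, so $\omega_k>0$ for all $k$. None can be estimated uniformly consistently if $n\le p^{1-c}$ for a fixed $c>0$.

### 1.4 Methods and credit

Polynomial approximation and moment-matching duality in functional estimation go back to [LNS, CL]. Cycle statistics are used in [LNW, KV]. Our upper bound shares several devices with [MMRS, BST]: Chebyshev moments, an orthogonal variance decomposition, rescaling away from the endpoints, and integrality of the eigenvalue counting function. Bounding total variation along a path between moment-matched spectra appears in Yang's work on linear sketches [Y].

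The main new tool is an exact Gaussian identity (Lemma 3). Along any path that preserves mixed moments, it replaces the score by a high-order statistic with very small variance. The matrices need not commute.

## 2. A variance bound for products

Write $(m)_r=m(m-1)\cdots(m-r+1)$. The symbol $\operatorname{avg}$ denotes the average over ordered tuples of distinct indices in $\{1,\dots,m\}$.

**Lemma 1.** *Let $Z_1,\dots,Z_m$ be i.i.d. centered real $d\times d$ matrices with*
$$\mathbb E\langle B,Z_1\rangle^2\le K\|B\|_F^2\quad\text{for all real }B.\tag{1}$$
*Let $1\le r\le m$, let $\|B_s\|\le1$, and put $V=\operatorname{avg}B_0Z_{i_1}B_1\cdots Z_{i_r}B_r$. Then*
$$\text{(a)}\ \ \mathbb E(\operatorname{tr}V)^2\le rK^r\frac{d(d+1)\cdots(d+r-1)}{(m)_r},\qquad \text{(b)}\ \ \mathbb E\|V\|_F^2\le K^r\frac{d(d+1)\cdots(d+r)}{(m)_r}.$$

*Proof.* (a) Absorb $B_0$ into $B_r$, and write $\operatorname{tr}(Z_1B_1\cdots Z_rB_r)=\langle t,Z_1\otimes\dots\otimes Z_r\rangle$. Let $\bar t=r!^{-1}\sum_{\pi\in S_r}\pi t$, where $\pi$ permutes the $r$ slots. Then
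$$\operatorname{tr}V=\binom mr^{-1}\sum_{i_1<\dots<i_r}\langle\bar t,Z_{i_1}\otimes\dots\otimes Z_{i_r}\rangle .$$
The summands are orthogonal. By (1), the $r$th tensor power of the covariance operator of $Z_1$ has norm at most $K^r$. Hence
$$\mathbb E(\operatorname{tr}V)^2\le\binom mr^{-1}K^r\|\bar t\|^2=\frac{K^r}{(m)_r}\sum_\pi\langle t,\pi t\rangle .$$

Up to transposition, $t$ is the operator $(B_1\otimes\dots\otimes B_r)P_c$ on $(\mathbb R^d)^{\otimes r}$, where $P_c$ permutes the factors by an $r$-cycle $c$. Also $\pi t=P_\pi tP_\pi^{-1}$. So $\langle t,\pi t\rangle$ is a product of traces of contractions, one for each cycle of $\sigma=\pi c\pi^{-1}c^{-1}$. It is therefore at most $d^{\operatorname{cyc}(\sigma)}$.

Each $\sigma$ arises from at most $r$ permutations $\pi$, because the centralizer of $c$ consists of its powers. The identity $\sum_{\sigma\in S_r}d^{\operatorname{cyc}(\sigma)}=d(d+1)\cdots(d+r-1)$ gives (a).

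(b) The entries of $V$ are $\operatorname{tr}(EV)$, where $E$ runs over matrix units. Apply the same argument to each entry and sum. Now $t$ has an extra slot for $E$, the cycle $c$ has length $r+1$, and $\pi$ fixes the extra slot. Only the identity power of $c$ fixes a point, so each $\sigma\in S_{r+1}$ arises at most once. ∎

## 3. Upper bounds in Theorems 1 and 2

Concavity of the logarithm gives $\rho\ge1/(2\sqrt n)$. The zero estimator therefore suffices for $n<32$. Assume $m=\lfloor n/2\rfloor\ge16$.

### 3.1 Reduction to a matrix mean

For sample $\alpha\in\{1,2\}$ and $i\le m$, put
$$W_{\alpha i}=\tfrac12(X_{\alpha,2i}-X_{\alpha,2i-1})(X_{\alpha,2i}-X_{\alpha,2i-1})^\top .$$
Its mean is $\Sigma_\alpha$. For symmetric $B$ and centered observations $\xi,\tilde\xi$, we have $\langle B,W\rangle=\frac12\xi^\top B\xi+\frac12\tilde\xi^\top B\tilde\xi-\xi^\top B\tilde\xi$. The three terms are uncorrelated, so the variance is at most $(\kappa/2+1)\|B\|_F^2$.

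Take $Y_i=W_{1i}-W_{2i}$ for two samples, and $Y_i=2W_{1i}-I$ for one sample. In both cases $M=\mathbb EY_i$ has norm at most 1, and $Y_i-M$ satisfies (1) with $K=2\kappa+4$. It suffices to estimate the spectrum of $M$. For one sample, the error for $\Sigma$ is half the error for $M$.

### 3.2 Chebyshev moments

Fix $a,b\in(0,1)$ and put
$$u=(1-a^2)^{-1/2},\qquad L=32eKu^2,\qquad \ell=\log\big(1+\sqrt{Lp/m}\big),\qquad k=\lfloor b\log p/\ell\rfloor .$$
In this section, $C$ depends only on $\kappa,a,b$. Concavity gives $\ell\ge\log p/(2\sqrt m)$, so
$$k\le2\sqrt m\le m/2,\qquad 1/m\le9\ell^2.\tag{2}$$

Let $T_j,U_j$ be the Chebyshev polynomials of the first and second kind. Define matrix kernels $h_j(y_1,\dots,y_j)$ by
$$h_0=I,\qquad h_1=y_1,\qquad h_{j+1}=2y_{j+1}h_j-h_{j-1}.$$
Then $\hat\tau_j=p^{-1}\operatorname{avg}\operatorname{tr}h_j(aY_{i_1},\dots,aY_{i_j})$ is unbiased for $\tau_j=p^{-1}\operatorname{tr}T_j(aM)$.

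**Lemma 2.** *For $1\le j\le k$, $\operatorname{Var}\hat\tau_j\le Cj^2\ell^2p^{2b-2}$.*

*Proof.* Write $y_i=aM+Z_i$. Solving the recurrence gives
$$h_j=T_j(aM)+\sum_{i=1}^jc_i\,U_{j-i}(aM)Z_ih_{i-1},\qquad c_1=1,\quad c_i=2\ (i>1).\tag{3}$$
Iterate (3). This expresses $h_j-T_j(aM)$ as a sum with one product for each nonempty subset of $\{Z_1,\dots,Z_j\}$. We have $\|T_i(aM)\|\le1$ and $\|U_i(aM)\|\le u$. So in a product containing $r$ of the $Z_i$, the norms of the deterministic factors multiply to at most $(2u)^r$.

After averaging, terms with different $r$ are orthogonal. For each $r$, apply the triangle inequality and Lemma 1(a). Use $r\le2^r$, $(m)_r\ge(m/2)^r$ and $(p+r)^r\le(2e)^r(p^r+r!)$ to get
$$p^2\operatorname{Var}\hat\tau_j\le\sum_{r=1}^j\binom jr^2\Big(\frac Lm\Big)^r(p^r+r!)\le(e^{j\ell}-1)^2+(e^{Lj^2/m}-1).\tag{4}$$
The first term is at most $j^2\ell^2e^{2j\ell}\le j^2\ell^2p^{2b}$. By (2), the second is at most $Le^{4L}j^2/m\le Cj^2\ell^2$. ∎

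### 3.3 Recovering the eigenvalues

Let $S(t)=\sum_{j\ge1}\sin(jt)/j$, which equals $(\pi-t)/2$ on $(0,2\pi)$. Put
$$S_k(t)=\sum_{j=1}^kw_j\frac{\sin jt}j,\qquad w_j=\frac{j\pi}{2k+2}\cot\frac{j\pi}{2k+2}\in(0,1).$$
Favard's classical theorem [F] states that $\int_{-\pi}^\pi|S-S_k|=\pi^2/(2k+2)$.

Let $\theta_i=\arccos(a\lambda_i(M))$, and let $F(\theta)=p^{-1}\#\{i:\theta_i\le\theta\}$ on $[0,\pi]$. Almost everywhere,
$$F(\theta)=\frac\theta\pi+\frac1{\pi p}\sum_i\big[S(\theta-\theta_i)+S(\theta+\theta_i)\big].$$
Replacing $S$ by $S_k$ gives
$$F_k(\theta)=\frac\theta\pi+\frac2\pi\sum_{j=1}^kw_j\tau_j\frac{\sin j\theta}j .$$
Define $\tilde F$ by the same formula with $\hat\tau_j$ in place of $\tau_j$. Write $e_0=F_k-F$ and $e_1=\tilde F-F_k$. Favard's theorem and the evenness of $|S-S_k|$ bound $e_0$. Parseval's identity and Lemma 2 bound $e_1$:
$$\int_0^\pi|e_0|\le\frac\pi{2k+2}\le\frac{\pi\ell}{2b\log p},\qquad \mathbb E\int_0^\pi e_1^2\le Ck\ell^2p^{2b-2}\le C\ell p^{2b-2}\log p.\tag{5}$$

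Let $\hat F(\theta)$ be the point of $\{0,1/p,\dots,1\}$ nearest to $\tilde F(\theta)$. The estimator is
$$\hat\theta_i=\operatorname{Leb}\{\theta\in[0,\pi]:\hat F(\theta)<i/p\},\qquad\hat\lambda_i=a^{-1}\cos\hat\theta_i .$$
Since $\theta_i=\operatorname{Leb}\{F<i/p\}$, its loss is at most $a^{-1}\int_0^\pi|\hat F-F|$.

**Theorem 1.** The function $F$ takes values in the grid. Hence
$$|\hat F-F|\le2|e_0+e_1|\,\mathbf 1\{|e_0+e_1|\ge1/(2p)\}\le4|e_0|+16p\,e_1^2 .$$
For the last step, consider separately $|e_1|\le|e_0|$ and $|e_1|>|e_0|$. Take $a=1/2$ and $b=1/4$. By (5), the risk is at most $C\ell/\log p\le C\rho$.

**Theorem 2.** We also have $|\hat F-F|\le|e_0|+|e_1|+1/(2p)$. In this regime $\ell\sim\frac12\log(p/n)$, and by (5) the last two terms contribute a negative power of $p$. The risk for $M$ is thus at most
$$(1+o(1))\,\frac\pi{4ab}\,\frac{\log(p/n)}{\log p}.$$
Letting $a,b\uparrow1$ proves the upper bounds for $R_{\rm diff}$ and $R_{\rm spec}$.

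For $R_{\rm dist}$, let $\sum_{j=0}^k\gamma_jT_j$ be the best approximation to $|x|$. It is bounded by 2, so $|\gamma_j|\le4$. The estimator $a^{-1}\sum_j\gamma_j\hat\tau_j$ has risk at most $a^{-1}E_k(|x|)+Ck^2\ell p^{b-1}$. Since $k\sim2b\log p/\log(p/n)\to\infty$, this is
$$(1+o(1))\,\frac\beta{2ab}\,\frac{\log(p/n)}{\log p}.$$
Again let $a,b\uparrow1$. ∎

## 4. Matching moments makes samples indistinguishable

Let $A=(A_1,A_2)$ be a pair of symmetric matrices of equal size, and write $\|A\|=\max_\alpha\|A_\alpha\|$. Direct sums and scalar multiples act on both components. Two pairs *match to order $k$* if their traces $\operatorname{tr}(A_{w_1}\cdots A_{w_j})$ agree for all words of length $1\le j\le k$.

For a $p\times p$ pair with $\|A\|<1$, define a law $Q(A)$ as follows. Draw one Haar orthogonal matrix $O$. Then draw $n_\alpha$ independent observations from $\mathcal N(0,O(I+A_\alpha)O^\top)$ for $\alpha=1,2$. Put $N=n_1+n_2$; we allow $n_2=0$. Multiplying all covariances by a common positive constant does not change the total variation distances below.

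**Lemma 3.** *Let $A(t)$, $0\le t\le t_1$, be a continuous, piecewise $C^1$ path of $d\times d$ pairs. Suppose they all match to order $k\ge1$, and $\|A(t)\|\le\delta<1$. Put $\Lambda=\int(\|\dot A_1\|_F+\|\dot A_2\|_F)\,dt$. Then, for $m\ge2k$,*
$$\operatorname{TV}\big(Q(A(0)\oplus0_m),\,Q(A(t_1)\oplus0_m)\big)\le\frac{\Lambda\sqrt N}{1-\delta}\Big(\frac{16\delta^2(N+k)}m\Big)^{k/2}.$$

*Proof.* **Step 1: reduction to the Gram matrix.** Let $X$ be the $(d+m)\times N$ data matrix before rotation. Two such matrices with the same Gram matrix differ by a left orthogonal factor. So the conditional law of $OX$ given $G_t=X^\top X$ does not depend on $t$. It suffices to compare the laws of $G_0$ and $G_{t_1}$.

The last $m$ rows of $X$ are independent standard Gaussian vectors $g_1,\dots,g_m\in\mathbb R^N$. The first $d$ rows form an independent vector $x\sim\mathcal N(0,\mathcal C)$ in $\mathbb R^d\otimes\mathbb R^N$, where
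$$\mathcal C=I+\mathcal A,\qquad\mathcal A=A_1\otimes\Pi_1+A_2\otimes\Pi_2 .$$
Here $\Pi_\alpha$ is the coordinate projection onto the indices of sample $\alpha$.

**Step 2: the Laplace transform.** For an $N\times N$ matrix $\Theta\succ0$,
$$\varphi_t(\Theta):=\mathbb Ee^{-\operatorname{tr}(\Theta G_t)/2}=\det\big(I+\mathcal C(I\otimes\Theta)\big)^{-1/2}\det(I+\Theta)^{-m/2}.$$
Put $R=I_d\otimes(I+\Theta^{-1})^{-1}$ and $\mathcal R=(\mathcal C+I\otimes\Theta^{-1})^{-1}=(R^{-1}+\mathcal A)^{-1}$. Then $\dot\varphi_t=-\frac12\varphi_t\operatorname{tr}(\dot{\mathcal A}\mathcal R)$. The resolvent identity gives
$$\mathcal R=\sum_{j=0}^{k-1}(-R\mathcal A)^jR+(-R\mathcal A)^k\mathcal R .$$
For $j<k$,
$$\operatorname{tr}\big(\dot{\mathcal A}(R\mathcal A)^jR\big)=\frac1{j+1}\frac d{dt}\operatorname{tr}\big[(\mathcal AR)^{j+1}\big]=0 .$$
Indeed, the last trace is a fixed linear combination of traces of words of length $j+1$ in $A(t)$, and these are constant. Therefore
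$$\dot\varphi_t=-\tfrac12\varphi_t\operatorname{tr}\big(\dot{\mathcal A}(-R\mathcal A)^k\mathcal R\big).\tag{6}$$

**Step 3: a substitute for the score.** For $y\sim\mathcal N(0,\Gamma)$ and positive definite $\Gamma,\Omega$,
$$\mathbb E\big[(\Gamma^{-1}yy^\top\Gamma^{-1}-\Gamma^{-1})\,e^{-y^\top\Omega y/2}\big]=-(\Gamma+\Omega^{-1})^{-1}\,\mathbb Ee^{-y^\top\Omega y/2}.\tag{7}$$
This holds because the tilted law has covariance $(\Gamma^{-1}+\Omega)^{-1}=\Gamma-\Gamma(\Gamma+\Omega^{-1})^{-1}\Gamma$. Define
$$H=\mathcal C^{-1}xx^\top\mathcal C^{-1}-\mathcal C^{-1},\qquad Z_i=g_ig_i^\top-I_N,$$
$$\Psi=\operatorname{avg}\ \dot{\mathcal A}\,(I\otimes Z_{i_1})\mathcal A\cdots(I\otimes Z_{i_k})\mathcal A,\qquad\xi_t=\tfrac12\operatorname{tr}(\Psi H).$$
Note that $\xi_t$ does not depend on $\Theta$.

The weight $e^{-\operatorname{tr}(\Theta G_t)/2}$ factors over the independent vectors $x,g_1,\dots,g_m$, and the indices $i_1,\dots,i_k$ are distinct. By (7), taking the weighted expectation replaces each $I\otimes Z_i$ by $-R$, and $H$ by $-\mathcal R$. Comparing with (6),
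$$\dot\varphi_t(\Theta)=\mathbb E\big[\xi_t\,e^{-\operatorname{tr}(\Theta G_t)/2}\big]\qquad\text{for every }\Theta\succ0.$$
A finite signed measure on the positive semidefinite cone is determined by its Laplace transform. Hence
$$\operatorname{Law}(G_{t_1})-\operatorname{Law}(G_0)=\int_0^{t_1}\mathbb E\big[\xi_t\mathbf 1\{G_t\in\cdot\}\big]\,dt,$$
and the total variation distance is at most $\int\mathbb E|\xi_t|\,dt$.

**Step 4: the size of $\xi_t$.** Given the $g_i$, the variable $\xi_t$ is a centered Gaussian quadratic form. So
$$\mathbb E\xi_t^2\le\tfrac12\mathbb E\|\mathcal C^{-1/2}\Psi\mathcal C^{-1/2}\|_F^2\le(1-\delta)^{-2}\,\mathbb E\|\Psi\|_F^2 .$$
Expand
$$\Psi=\sum_{w\in\{1,2\}^{k+1}}\big(\dot A_{w_0}A_{w_1}\cdots A_{w_k}\big)\otimes\operatorname{avg}\big(\Pi_{w_0}Z_{i_1}\Pi_{w_1}\cdots Z_{i_k}\Pi_{w_k}\big).$$
The $Z_i$ satisfy (1) with $K=2$. The triangle inequality, Lemma 1(b) and $(m)_k\ge(m/2)^k$ give
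$$\big(\mathbb E\|\Psi\|_F^2\big)^{1/2}\le(\|\dot A_1\|_F+\|\dot A_2\|_F)\,(2\delta)^k\sqrt N\,\Big(\frac{4(N+k)}m\Big)^{k/2}.$$
Integrating over $t$ proves the lemma. ∎

Any two matching pairs can be joined by such a path, at the cost of a small fraction of the coordinates.

**Theorem 4.** *Let $A,B$ be $q\times q$ pairs that match to order $k\ge1$, with $\|A\|,\|B\|\le\delta<1$. Let $0<\varepsilon<1/4$ and $p\ge2kq/\varepsilon^2$. There are an integer $r$ with $(1-3\varepsilon)p\le rq\le p$ and a pair $D$ of size $p-rq$ such that*
$$\operatorname{TV}\big(Q(A^{\oplus r}\oplus D),\,Q(B^{\oplus r}\oplus D)\big)\le\frac{4\pi k\,\delta\sqrt{pN}}{\varepsilon(1-\delta)}\Big(\frac{16\delta^2(N+k)}{\varepsilon p}\Big)^{k/2}.\tag{8}$$
*The pair $D$ is a direct sum of a zero pair and pairs $sA$ with $0\le s\le1$.*

*Proof.* Put $J=\lceil k/\varepsilon\rceil\le2k/\varepsilon$, $v=\lfloor(1-\varepsilon)p/((J+k)q)\rfloor$ and $r=Jv$. Then
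$$\frac{rq}p\ge\frac{1-\varepsilon}{1+\varepsilon}-\frac{Jq}p\ge1-3\varepsilon,\qquad m:=p-(J+k)vq\ge\varepsilon p\ge2k.$$
For $0\le i\le k$, let
$$s_i(t)=\tfrac12\Big(1+\cos\Big(t+\frac{2\pi i}{k+1}\Big)\Big).$$
For $j\le k$, the sum $\sum_is_i(t)^j$ is constant. This is because averaging over $k+1$ equally spaced angles removes the frequencies $1,\dots,k$.

Start with $J$ main blocks $A^{\oplus v}$ and $k$ auxiliary blocks $s_i(0)A^{\oplus v}$, $1\le i\le k$. As $t$ runs from $0$ to $2\pi$, scale one main block by $s_0(t)$, and let the auxiliary blocks be $s_i(t)A^{\oplus v}$. The main block vanishes at $t=\pi$. From then on, let it be $s_0(t)B^{\oplus v}$.

This path is continuous and piecewise $C^1$. Its word traces of length at most $k$ are constant, because $A$ and $B$ match. At $t=2\pi$, one main block has become $B^{\oplus v}$, and the auxiliary blocks have returned to their initial values.

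Repeat for each main block. Since $|\dot s_i|\le1/2$, the total length is $\Lambda\le2\pi J\delta\sqrt p$. Apply Lemma 3, and let $D$ consist of the auxiliary blocks and $0_m$. ∎

## 5. Lower bounds in Theorems 1 and 2

We use two standard facts (see [LNS, CL]).

*Two-point bound.* Suppose the target is constant under each of two priors, and its two values are at distance $\Delta$. Then the minimax risk is at least $\frac\Delta2(1-\operatorname{TV})$, where TV is the distance between the two mixture laws. All our targets are constant under a common rotation of the pair.

*Duality.* For continuous $f$, there are probability measures $\nu_0,\nu_1$ on $[-1,1]$ with equal moments through order $k$ and
$$\int f\,d\nu_1-\int f\,d\nu_0=2E_k(f).\tag{9}$$
No such pair has a larger difference.

We need a version of (9) with equal weights and exact matching.

**Lemma 4.** *Let $f$ be 1-Lipschitz and $k\ge1$. There are $q\le2\cdot6^k$ and $x,y\in[-1,1]^q$ with $\sum_ix_i^j=\sum_iy_i^j$ for $j\le k$, and*
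$$\frac1q\sum_i\big(f(x_i)-f(y_i)\big)\ge2E_k(f)-10k2^{-k}.$$

*Proof.* Start with $q_0=6^k$ equally spaced quantiles $x_i$ of $\nu_1$ and $y_i$ of $\nu_0$. This changes each distribution function by at most $1/q_0$. The total variation of $T_j$ is $2j$, and that of $f$ is at most 2. Hence the discrepancies $d_j=\sum_i(T_j(x_i)-T_j(y_i))$ satisfy $|d_j|\le4k$ for $j\le k$. Also $\sum_i(f(x_i)-f(y_i))\ge2q_0E_k(f)-4$.

We cancel $d_1,\dots,d_k$ in turn. Let $\mathcal Z_j(\theta)$ be the list of points $\cos((\theta+2\pi i)/j)$, $0\le i<j$. Over this list, each of $T_1,\dots,T_{j-1}$ sums to 0, and $T_j$ sums to $j\cos\theta$.

Suppose that before step $j$ all discrepancies are at most $b_j=4k3^{j-1}$ in absolute value. Append $c_j=\lceil b_j/(2j)\rceil$ copies of $\mathcal Z_j(\theta)$ to $x$, and as many copies of $\mathcal Z_j(\pi-\theta)$ to $y$. This leaves $d_1,\dots,d_{j-1}$ unchanged and adds $2jc_j\cos\theta$ to $d_j$. Choose $\theta$ to cancel $d_j$. Each list gains $jc_j\le b_j$ points, so all discrepancies remain at most $3b_j=b_{j+1}$.

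In total, $q-q_0\le2k3^k\le6^k$. Each added pair of points lowers the $f$-difference by at most 2, and $E_k(f)\le1$. The final difference is therefore at least $2qE_k(f)-4-8k3^k$. Divide by $q\ge6^k$. ∎

### Theorem 1

By symmetry assume $n=n_1$. Fix $\Sigma_2=I/2$. The second sample is then uninformative, so we discard it and take $N=n$. A gap in $p^{-1}\|\Sigma_1-I/2\|_*$ implies at least the same gap in both spectral losses. It suffices to produce a gap $c\rho$ with $\operatorname{TV}\le1/2$.

Let $p_0$ be a large absolute constant. For $p\le p_0$, compare $\Sigma_1=I/2$ with $(1+c/\sqrt{np})I/2$. The Kullback–Leibler divergence between the samples is $O(c^2)$, and $\rho\le C/\sqrt n$. Pinsker's inequality finishes this case.

Let $p>p_0$. We may assume $n\ge\sqrt p$. Indeed, risk decreases with $n$, we always have $\rho\le2$, and $\rho$ is bounded below at $n=\lceil\sqrt p\rceil$.

By Bernstein's theorem, there is $k_0$ with $2E_k(|x|)-10k2^{-k}\ge\beta/k$ for all $k\ge k_0$. Put
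$$g=\log\max(1,p/n),\qquad\delta=e^{-8}\min\big(1,\sqrt{p/n}\big),\qquad k=\max\Big(k_0,\Big\lceil\frac{4\log p}{10+g}\Big\rceil\Big),\qquad\varepsilon=\tfrac15 .$$
For $p_0$ large, $k\le\frac12\log p\le n$ and $p\ge100k6^k$.

Take $x,y$ from Lemma 4 with $f=|\cdot|$. Apply Theorem 4 to $A=(\delta\operatorname{diag}x,0)$ and $B=(\delta\operatorname{diag}y,0)$, and multiply all covariances by $1/2$. We have
$$\frac{16\delta^2(n+k)}{\varepsilon p}\le\frac{160\delta^2n}p\le e^{-10-g},\qquad\delta\sqrt{pn}\le p .$$
So (8) is at most $Ck/p\le1/2$. The gap in the normalized nuclear norm is at least $\frac25\cdot\frac\delta2\cdot\frac\beta k$.

Finally, $\delta/k\ge c\rho$. For $n\ge p$, this follows from $\rho\le\sqrt{p/n}/\log p$. For $n<p$, it follows from $\rho\le\min(2,(1+g)/\log p)$. ∎

### Theorem 2

We first recall, with a short proof, a fact due to Nikol'skii: there are 1-Lipschitz functions $f_k$ with $E_k(f_k)\ge(1-o(1))\pi/(2k)$.

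Fix a polynomial $\psi\ge0$ on $[-1,1]$ with $\frac1{2\pi}\int_0^{2\pi}\psi(\cos\theta)\,d\theta=1$, and put $J=k+\deg\psi+1$. Place mass $\psi(\cos\theta)/J$ at $\cos\theta$. Use the $J$ angles $2\pi i/J$ for one measure, and the $J$ angles $(2i+1)\pi/J$ for another. Both grids integrate trigonometric polynomials of degree less than $J$ exactly. So these are probability measures with the same first $k$ moments.

Let $f_k$ be the distance to the set $\{\cos(2\pi i/J)\}$. Then
$$2E_k(f_k)\ge\frac\pi J\Big(\frac1{2\pi}\int_0^{2\pi}|\sin\theta|\,\psi(\cos\theta)\,d\theta+o(1)\Big).$$
Letting $\psi$ concentrate near 0 proves the fact.

Now fix $\delta<1$ and small $\varepsilon,\eta>0$, and put $k=\lceil(2+\eta)\log p/\log(p/n)\rceil$. Then $k\to\infty$, $k=o(\log p)$, and eventually $k\le n$. Apply Lemma 4 to $f=f_k$ or $f=|\cdot|$, so that $q=p^{o(1)}$. Apply Theorem 4 to
$$A=(\delta\operatorname{diag}x,-\delta\operatorname{diag}x),\qquad B=(\delta\operatorname{diag}y,-\delta\operatorname{diag}y),$$
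and multiply all covariances by $1/2$. The bound (8) is at most
$$Ckp\,(Cn/p)^{k/2}\le p^{-\eta/2+o(1)}\to0.$$

The two values of $p^{-1}\operatorname{tr}\big[\delta f((\Sigma_1-\Sigma_2)/\delta)\big]$ differ by at least $(1-3\varepsilon)\delta\,(2E_k(f)-o(1/k))$. The function $\delta f(\cdot/\delta)$ is 1-Lipschitz, and it equals $|\cdot|$ when $f=|\cdot|$. The two-point bound gives
$$R_{\rm diff}\ge(1-3\varepsilon)\delta\,\frac{\pi-o(1)}{2k},\qquad R_{\rm dist}\ge(1-3\varepsilon)\delta\,\frac{\beta-o(1)}k .$$
In this construction $\Sigma_1=(I+\Sigma_1-\Sigma_2)/2$. Discarding the second sample therefore gives half of the first bound for $R_{\rm spec}$. Let $\delta\uparrow1$ and $\varepsilon,\eta\downarrow0$. ∎

## 6. Proof of Theorem 3

**Upper bound.** Estimate the mixed moment of a word $w$ of length $j\le k$ by $p^{-1}\operatorname{avg}\operatorname{tr}(W_{w_1i_1}\cdots W_{w_ji_j})$. This is unbiased. Put $Y_i=W_{1i}\oplus W_{2i}$ and $B_s=e_{w_s}e_{w_{s+1}}^\top\otimes I_p$, where $e_1,e_2$ is the standard basis of $\mathbb R^2$ and $w_{j+1}=w_1$. The trace equals $\operatorname{tr}(Y_{i_1}B_1\cdots Y_{i_j}B_j)$.

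Expand each $Y_i$ about its mean and apply Lemma 1(a) with $d=2p$. The variance is at most $C_{k,\kappa}\,p^{-2}\sum_{r=1}^k(p/n)^r\to0$. So the resulting estimate $\hat{\mathbf m}$ of $\mathbf m_k$ is uniformly consistent.

Output the midpoint of the range of $\Phi$ on $\{\Sigma\in\mathcal S:|\mathbf m_k(\Sigma)-\hat{\mathbf m}|<\zeta/2\}$, or 0 if this set is empty. The set contains the true pair with probability tending to one, and $\Phi$ is bounded. Letting $\zeta\downarrow0$ shows that the limit superior of the minimax risk is at most $\omega_k(\Phi)$.

**From approximate to exact matching.** Let $\mathcal V$ be the span of all differences $\mathbf m_k(\Sigma)-\mathbf m_k(\Sigma')$. Finitely many differences span it. Replacing a pair by a direct sum of its copies does not change $\mathbf m_k$, so we may take all the pairs involved to have one size.

The pairs of that size form a convex body on which $\mathbf m_k$ is polynomial. The ranges of its differentials at interior points lie in $\mathcal V$. They also span $\mathcal V$, since a linear form that annihilates them all is constant on the image of the body. Choose finitely many interior points whose ranges together span $\mathcal V$, and let $\Xi$ be their direct sum.

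The differential of $\mathbf m_k$ at $\Xi$ is onto $\mathcal V$. By the implicit function theorem, there is $\zeta_0>0$ such that every vector in $\mathcal V$ of norm at most $\zeta_0$ equals $\mathbf m_k(\Xi')-\mathbf m_k(\Xi)$ for some $\Xi'\in\mathcal S$.

**Lower bound.** Fix $\eta>0$, and take $j,\zeta$ from the definition of continuity. Choose a rational $\varepsilon\in(0,1/4)$ and $\delta\in(0,1)$ with $8\varepsilon+j(1-\delta)\le\zeta$. Choose $\Sigma,\Sigma'\in\mathcal S$ such that
$$|\Phi(\Sigma)-\Phi(\Sigma')|\ge2\omega_k(\Phi)-\eta,\qquad v:=\mathbf m_k(\Sigma)-\mathbf m_k(\Sigma')\ \text{ satisfies }\ |v|\le\varepsilon\zeta_0 .$$
Modify the two pairs in three steps.

1. Pick $\Xi'$ with $\mathbf m_k(\Xi')-\mathbf m_k(\Xi)=(1-\varepsilon)v/\varepsilon$. Using direct sums of a common size $q$, mix $\Sigma$ with $\Xi$, and $\Sigma'$ with $\Xi'$, in proportions $1-\varepsilon$ and $\varepsilon$. The results match exactly to order $k$.
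2. Put $c_0=(1+l)/2$, and replace each matrix $M$ by $c_0I+\delta(M-c_0I)$. The pairs now have the form $c_0(I+A)$ and $c_0(I+B)$, where $A,B$ match to order $k$ and have norm at most $\delta$.
3. Enlarge them to size $p$ using Theorem 4.

All pairs stay in $\mathcal S$. The three steps change $\mathbf m_j$ by at most $2\varepsilon$, $j(1-\delta)$ and $6\varepsilon$, respectively. So the final values of $\Phi$ differ by at least $2\omega_k(\Phi)-3\eta$.

The numbers $q,k,\varepsilon,\delta$ do not depend on $p$. Hence (8) is $O\big((n^{k+1}/p^{k-1})^{1/2}\big)$, which tends to 0 because $n=o(p^{1-2/(k+1)})$. Apply the two-point bound and let $\eta\downarrow0$. Only Gaussian laws were used. ∎

## 7. Computation

The rate of Theorem 1 is attained with polynomially many arithmetic operations in the following two cases. Only the averages $\hat\tau_j$ need discussion.

**The case $n\le p$.** Here $k=O(\log p)$, and we may assume $k\ge1$. Replace the $Y_i$ by the means of $2k$ disjoint groups of size $\lfloor m/(2k)\rfloor$. This at most doubles the ratio $K/m$, so (4) holds with $L$ doubled, and we define $\ell$ and $k$ with that value. The recurrence for $h_j$ computes the sum over all orderings of each subset of groups from the sums for smaller subsets. There are $4^k=p^{O(1)}$ subsets.

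**Sub-Gaussian data.** Suppose the centered one-dimensional marginals have bounded sub-Gaussian norm. Draw i.i.d. weights $\chi_i=2e^{\mathrm i\phi_i}$, where $\phi_i$ has density $(1+\cos\phi)/(2\pi)$. Then $\mathbb E\chi_i=1$ and $\mathbb E\chi_i^r=0$ for $r\ge2$. Put $z=m^{-1}\sum_i\chi_i$ and $\bar Y=am^{-1}\sum_i\chi_iY_i$, and define
$$H_0=I,\qquad H_1=\bar Y,\qquad H_{j+1}=2\bar YH_j-z^2H_{j-1}.$$
By induction, $H_j=m^{-j}\sum\chi_{i_1}\cdots\chi_{i_j}h_j(aY_{i_1},\dots,aY_{i_j})$, summed over all tuples. Averaging over the weights removes the tuples with a repeated index, so
$$\hat\tau_j=\frac{m^j}{(m)_j}\,\mathbb E_\chi\big[p^{-1}\operatorname{Re}\operatorname{tr}H_j\big],\qquad\frac{m^j}{(m)_j}\le e^{j^2/m}\le e^4 .$$

Let $\eta=2\|\bar Y-aM\|+|z^2-1|$. Solving the recurrence as in (3) gives $\|H_j\|\le(1+u\eta)^j$. Bernstein's inequality and a net of the unit sphere show that, with probability at least $1-Ce^{-t}$,
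$$\eta\le C\Big(\sqrt{\tfrac{p+t}m}+\tfrac{p+t}m\Big).$$
On this event $\log(1+u\eta)\le C\ell+C\sqrt{t/m}$. Since $k\ell\le\log p$ and $k\le2\sqrt m$, we get $\|H_j\|^2\le p^Ce^{C\sqrt t}$. Hence $\mathbb E\|H_j\|^2\le p^{O(1)}$. An average of $mp^{O(1)}$ independent draws of the weights is therefore unbiased and still satisfies the bound of Lemma 2.
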